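\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\DTIME}{\mathrm{DTIME}}
\newcommand{\NTIME}{\mathrm{NTIME}}
\newcommand{\IP}{\mathrm{IP}_3\mathrm{TIME}}
\newcommand{\F}{\mathbb{F}}

\title{A note on verifying computations faster than running them}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every computation of $T$ steps of a deterministic multitape Turing machine on an input of length $n$ has a three-message interactive proof whose verifier is a multitape Turing machine running in time $O(n+T/\log^*T)$. There is no restriction on the space or the depth of the computation, and soundness is unconditional. It follows that, for every polynomial time bound $n^a$, three-message interactive proofs are strictly more powerful than deterministic machines.
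\end{abstract}

\section{Introduction}

A deterministic multitape Turing machine can be simulated at a saving if time is exchanged for space or for alternation. The next theorem collects three results of this kind, due to Williams \cite{Wil25} (improving on \cite{HPV77}), to Dymond and Tompa \cite{DT85}, and to Paul, Pippenger, Szemer\'edi and Trotter \cite{PPST83}. Our conventions are explained in Section~\ref{sec:prelim}.

\begin{thm}\label{thm:known}
For every admissible time bound $T$, the class $\DTIME(T)$ is contained in each of
\[
\mathrm{DSPACE}\big(\sqrt{T\log T}\big),\qquad
\mathrm{ATIME}(n+T/\log T),\qquad
\Sigma_4\mathrm{TIME}(n+T/\log^*T).
\]
\end{thm}

The last inclusion is the heart of the proof that $\DTIME(n)\ne\NTIME(n)$. Gupta \cite{Gup96} later showed that two quantifier blocks suffice for a speed-up. In these simulations a referee saves time because a second player, who knows the whole computation, points to the place where the first player has cheated. A single wrong step can change the outcome, so it is hard to see how a referee could manage without this help.

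Fast interactive proofs, which have only one prover, are known for restricted computations. They exist for small depth \cite{GKR15} and for small space \cite{RRR16,CHKX26}, and a recent preprint gives Merlin--Arthur protocols for computations bounded in both time and space \cite{Short26}. These results do not save time when depth and space are both comparable to $T$. To our knowledge, it was open whether \emph{every} computation can be proved to a verifier of the same machine model in time $o(T)$, even with an unbounded number of messages.

We show that three messages are enough. The saving is the same as in \cite{PPST83}: both universal quantifier blocks of their theorem can be replaced by coin tosses (Theorem~\ref{thm:main}). As a consequence, three-message proofs with verification time $n^a$ recognise a language outside $\DTIME(n^a)$, for every $a\ge1$ (Corollary~\ref{cor:sep}). The corresponding statement for nondeterministic machines is open for all integers $a\geq2$.

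The proof has two main ingredients. The segregator argument of \cite{PPST83} yields a short hint from which any one part of the computation can be recomputed quickly. Checksums, used as in the batch verification protocols of Reingold, Rothblum and Rothblum \cite{RRR16,RRR18}, force a cheating prover to lie about many parts, so that a random sample exposes him. Since the saving is only $\log^*T$, we cannot afford the logarithmic overheads that usually come with algebraic proof systems. We avoid them by keeping all long messages over small integers and by expressing correctness through a sum of squares.

\medskip\noindent\textbf{Organisation.}
Section~\ref{sec:prelim} contains the definitions. Section~\ref{sec:records} describes a run by one polynomial and a list of equations, and Section~\ref{sec:hint} constructs the hint. The protocol, the main theorem and the separation are in Section~\ref{sec:protocol}. Section~\ref{sec:final} discusses what remains open.

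\section{Preliminaries}\label{sec:prelim}

We let $[m]=\{0,\dots,m-1\}$. Logarithms are binary, and $\log^*n$ is the least $i\ge1$ such that the $i$-fold logarithm of $n$ is at most $1$.

All machines, including verifiers, are multitape Turing machines with two-way infinite tapes. The input is written in cells $0,\dots,n-1$ of the first tape, and the heads start at cell $0$. (For sublinear space bounds the input is read-only, as usual.) Time classes absorb constant factors. A function $T$ is \emph{admissible} if $T(n)\ge n$ and the binary representation of $T(n)$ can be computed from $1^n$ in time $O(n+\sqrt{T(n)})$.

A language belongs to $\IP(S)$ if it has a proof system of the following form. The prover sends a message, the verifier replies with a string of random bits, and the prover sends a second message. The verifier then decides, and may toss further coins while doing so. The verifier always runs in time $O(S(n))$. Inputs in the language are accepted with probability $1$ for some prover. Other inputs are accepted with probability at most $1/3$ for every prover, however powerful. Clearly $\NTIME(S)\subseteq\IP(S)$.

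In Sections~\ref{sec:records}--\ref{sec:protocol} we fix a deterministic machine $M$ with $\kappa$ tapes that runs in time $O(T(n))$, where $T$ is admissible, and an input $x$ of length $n$. We write $T$ for a power of two of order $T(n)$ that bounds the running time. After halting, $M$ idles, so its \emph{run} has exactly $T$ steps. Implicit constants may depend on $M$. We assume that $T$ is sufficiently large, since finitely many inputs can be decided by a table.

We use three elementary facts about Turing machines. Counting up to $m$, or down from $m$, in binary takes $O(m)$ steps. A list of $N=O(T)$ items of $O(\log T)$ bits can be sorted in $O(N\log^2T)$ steps. An arithmetic operation modulo a prime $p<2T$, including division, takes $O(\log^3T)$ steps.

\section{Describing a Run with One Polynomial and a List of Equations}\label{sec:records}

In this section we encode the run by $O(T)$ bits, in a form that can be checked algebraically.

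Let $B$ be the least power of two with $B\ge\log^{10}T$. We cut the run into $N=T/B$ \emph{slices} of $B$ steps, and each tape into \emph{segments} of $B$ cells. The \emph{window} of a slice consists, on each tape, of the segment in which the head starts and the two segments on either side of it. We say that the slice \emph{visits} these $5\kappa$ segments. During the slice each head stays in the middle three segments of its window.

A \emph{record} is a bit string of length $L=(10\kappa+2)\ell$, divided into \emph{fields} of a suitable common length $\ell=O(B)$:
\begin{enumerate}[--]
\item a \emph{header}, giving the state and the head positions, relative to the window, at the beginning and at the end of a slice;
\item $5\kappa$ \emph{in-fields} and $5\kappa$ \emph{out-fields}, giving the contents of the visited segments at the beginning and at the end;
\item a \emph{certificate}, to be specified below.
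\end{enumerate}
We use a fixed binary encoding and pad each field with zeros. A record is \emph{correct} if its header, in-fields and out-fields describe $B$ consecutive steps of $M$ in which every head starts in the middle segment.

The first lemma rests on a standard idea, namely locally checkable certificates of linear length; compare \cite{Lyn82,GS89}.

\begin{lem}\label{lem:Q}
There is a polynomial $Q$ in $L$ variables, with integer coefficients and of degree at most $\Delta=O(\log B)$, such that:
\begin{enumerate}[\upshape(a)]
\item $Q\ge0$ on $\mathbb{R}^L$, and every real zero of $Q$ is a correct record.
\item From the state, the relative head positions and the window at the beginning of a slice, one can compute in time $O(B)$ a zero of $Q$ that describes this slice.
\item $Q$ can be evaluated modulo a prime $p<2T$ in time $(\log T)^{O(1)}$. If all coordinates of $y\in\mathbb{R}^L$ have absolute value at most $W$, then $Q(y)\le B^{O(1)}(1+W)^\Delta$.
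\end{enumerate}
\end{lem}

\begin{proof}
Let $b$ be the least power of two with $b\ge\log B$. Cut the window into \emph{words} of $b$ cells, each with an address of $O(\log B)$ bits. Cut the slice into \emph{stages} of $b$ steps. In one stage, each head stays in the word where it starts and the two adjacent words. These words lie in the window.

An \emph{access} consists of an address, an old content and a new content. The certificate contains a list of accesses: first an \emph{opening} access for every word, then $3\kappa$ accesses for every stage, and finally a \emph{closing} access for every word. It also contains the state and the head positions at every stage boundary. Every access that is not an opening access carries a pointer to a position in the list. Altogether these are $O(B/b)$ items of $O(b)$ bits. We require that all items are well-formed and that the following hold.
\begin{enumerate}[(1)]
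\item The opening and closing accesses have the prescribed addresses. The new contents of the former agree with the in-fields, and the old contents of the latter agree with the out-fields. The first and last stage boundaries agree with the header, and the heads start in the middle segments.
\item The accesses of each stage have the addresses determined by the head positions at its beginning. Running $M$ for $b$ steps on their old contents produces their new contents and the next stage boundary.
\item The pointer of an access leads to an earlier access with the same address, whose new content is the old content of the given access. No two pointers are equal.
\end{enumerate}
Let $w_0<w_1<\cdots$ be the positions of the accesses to one address. Only $w_0$ is an opening access. By (3), $w_1$ points to $w_0$, and then by induction $w_{i+1}$ points to $w_i$. So every access reads what the preceding access to that address wrote. With (1) and (2), this shows that the record is correct.

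The requirements are a conjunction of $B^{O(1)}$ conditions on $O(\log B)$ bits each; for (3), use one condition per access and one per pair of accesses. Truth tables turn them, in time $B^{O(1)}$, into a CNF with $B^{O(1)}$ clauses of width $O(\log B)$. Write the literals as $y_c$ and $1-y_c$, and put
\[
Q(y)=\sum_{c\in[L]}(y_c^2-y_c)^2+\sum_{\text{clauses }C}\ \prod_{\xi\in C}(1-\xi)^2 .
\]
The real zeros of $Q$ are exactly the satisfying assignments. This gives (a), and (c) can be read off the formula.

For (b), store each tape of the window on a separate tape, as a sequence of blocks of $O(b)$ bits. A block holds the address of a word, its content and the position of its latest access. A stage concerns three adjacent blocks per tape, and the next stage concerns the same blocks shifted by at most one. Hence a stage can be simulated, and its accesses and pointers written down, in time $O(b)$. The opening and closing accesses take one pass each.
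\end{proof}

We call the string computed in (b) \emph{the record} of the slice.

It remains to say how the slices fit together. A \emph{skeleton} is a list of $N+1$ entries, each consisting of a state and $\kappa$ absolute head positions. We require that the first entry is that of the initial configuration, that the last state is accepting, and that each head moves by at most $B$ from one entry to the next. A skeleton has $O(N\log T)$ bits and determines a window for every slice. A \emph{link} consists of a segment and two slices $s'<s$ that visit it, with no visit in between. There are at most $5\kappa N$ links.

The \emph{equations} of a skeleton are the following conditions on a sequence of $N$ records.
\begin{enumerate}[(E1)]
\item The header of record $s$ is the one determined by entries $s$ and $s+1$.
\item For every link, the out-field of its segment in record $s'$ equals the in-field of this segment in record $s$.
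\item If $s$ is the first slice to visit a segment, the corresponding in-field of record $s$ encodes the initial content of this segment on input $x$.
\end{enumerate}
Each equation says that a field equals another field or a known string.

\begin{lem}\label{lem:skeleton}
If $M$ accepts $x$, then the records of its slices satisfy the equations of the skeleton of its run. Conversely, if some sequence of correct records satisfies the equations of some skeleton, then $M$ accepts $x$.
\end{lem}

\begin{proof}
The first statement holds by definition. For the second, we show by induction on $s$ that after $sB$ steps the state and head positions of $M$ are those of entry $s$. We also show that every segment then holds the content given by the out-field of its last visit, or its initial content if there was no visit. By (E1)--(E3) and the induction hypothesis, record $s$ starts from the true state, head positions and window. Since it is correct, it ends with the true ones, and nothing outside the window changes. For $s=N$ we find that $M$ is in an accepting state.
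\end{proof}

\section{Recomputing Parts of a Run from a Short Hint}\label{sec:hint}

We now group the slices into a small number of rows, and construct a hint from which the records of any one row can be obtained quickly. The combinatorial argument is that of the segregator theorem in \cite{PPST83}. We include it because we need each row to depend on at most $k^{1/6}$ of the $k$ rows.

Let $t_0=2$ and $t_{j+1}=t_j^{6t_j}$. These numbers are powers of two, and $t_j>j$. Let $J$ be maximal with $t_{2J}\le\log\log T$. One step of the recursion is bounded by three exponentiations, so $J=\Omega(\log^*T)$. A \emph{level} is an integer $j$ with $J\le j<2J$. It determines the parameters
\[
t=t_j,\qquad u=t^t,\qquad k=t_{j+1}=u^6,\qquad h=N/k .
\]
Note that
\begin{equation}\label{eq:sizes}
J\le t\le u\le k\le\log\log T .
\end{equation}
At this level, we group the slices into $k$ \emph{rows} of $h$ consecutive slices, and the rows into $t$ \emph{periods} of $k/t$ consecutive rows. The rows of level $j$ are the periods of level $j+1$. On each tape, a row visits an interval of at most $h+4$ segments.

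An \emph{array} is a sequence $y=(y_s)_{s\in[h]}$ of vectors of length $L$. It has $hL=O(T/k)$ entries. The records of row $i$ form an array $z_i=(z_{i,s})_{s\in[h]}$ of bits.

A \emph{description} of a row consists of its initial state and head positions, the intervals that it visits, and the initial contents of these intervals. The contents are listed from left to right, using three kinds of items:
\begin{enumerate}[--]
\item a literal string;
\item a number of blank segments;
\item a \emph{reference}, which names a row in an earlier period and a range of segments, and stands for the contents of these segments at the end of that row.
\end{enumerate}
A \emph{hint} is a list of $k$ descriptions, one per row. Each has at most $t$ references and length at most $c_0T/k$, and the total length is at most $c_0(n+T/J)$. Here $c_0$ is a sufficiently large constant. A hint is \emph{truthful} if all its descriptions agree with the run of $M$ on $x$.

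\begin{lem}\label{lem:hint}
For some level there is a truthful hint.
\end{lem}

\begin{proof}
Call a link of the run \emph{internal} at a level if its two slices lie in different rows of the same period. The partitions into periods are nested, so a link is internal at no more than one level. Choose a level with at most $5\kappa N/J$ internal links.

Consider one tape. After each row, colour every segment with the last row that has visited it, using an extra colour for unvisited segments. The colouring before row $i$ divides the interval visited by row $i$ into maximal monochromatic \emph{pieces}. If there are $w_i$ of them, then row $i$ replaces $w_i$ maximal monochromatic intervals of the tape by at most three. The number of such intervals starts at $1$ and stays positive, so $\sum_iw_i\le3k$. Over all tapes there are therefore at most $3\kappa k$ pieces. Call a row \emph{heavy} if it has more than $t$ pieces. By \eqref{eq:sizes}, at most $3\kappa k/J$ rows are heavy.

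We describe heavy rows literally. This takes $O(k/J)\cdot O(T/k)=O(T/J)$ bits. In the other rows, we treat each piece according to its colour.

If the colour is a row of the same period, we describe the piece literally. Each segment in such a piece gives rise to a different internal link. So these pieces take $O(N/J)\cdot O(B)=O(T/J)$ bits in total.

If the piece has not been visited before, we describe its segments that meet the input literally, and the others as blank. Each segment is visited for the first time at most once, so these literals take $O(n+B)$ bits in total.

If the colour is a row of an earlier period, we use a reference. There are at most $t$ of them per row, because the row is not heavy.

All remaining information takes $O(k\log T)$ bits. The bounds on the total length and on the length of each description follow.
\end{proof}

The verifier cannot tell whether a hint is truthful. All we need is that every hint determines some arrays, and that a few of them can be computed quickly.

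\begin{lem}\label{lem:gen}
With every hint one can associate arrays of bits $z^*_0,\dots,z^*_{k-1}$ such that:
\begin{enumerate}[\upshape(a)]
\item If the hint is truthful, then $z_i^*=z_i$ for all $i$.
\item Given the hint and a list of $3u^2$ row numbers $i$, the corresponding arrays $z_i^*$ can be computed in total time $O(n+T/J)$.
\end{enumerate}
\end{lem}

\begin{proof}
The \emph{cone} of row $i$ consists of $i$ and all rows that can be reached from it by references. References lead to earlier periods, so the cone has at most $1+t+\dots+t^{t-1}\le u$ rows.

Consider the following procedure, whose input is $i$ and the descriptions of the rows in its cone. It treats these rows in increasing order. For each row it assembles the initial contents, simulates the row slice by slice, and stores the final contents of the visited intervals. For row $i$ it also outputs the records.

Suppose that the hint is truthful. Then the output is $z_i$. The windows of consecutive slices are shifted by at most one segment, so by Lemma~\ref{lem:Q}(b) the simulation of a row takes time $O(T/k)$. A reference is resolved by one pass over the stored contents, which have length $O(uT/k)$. There are at most $tu\le u^2$ references in the cone. Hence the procedure takes at most $c_1u^3T/k$ steps, for a constant $c_1$.

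For an arbitrary hint, let $z_i^*$ be the output of the procedure if it produces an array of bits within this number of steps. Otherwise let $z_i^*$ be the zero array. This depends only on the hint and on $i$, and (a) holds.

For (b), make one pass over the hint to collect the references, and compute the cones. In a second pass, copy the descriptions of all rows in the required cones to another tape. There are at most $3u^3$ of them. For each requested row, extract its cone from this copy and run the procedure with a clock. This takes time $O(u^3T/k)$ per requested row. The total time is
\[
O(n+T/J)+O(u^5T/k)=O(n+T/J+T/u)=O(n+T/J).\qedhere
\]
\end{proof}

\section{Verifying a Run with Three Messages}\label{sec:protocol}

Recomputing a few random rows is not enough, because a false hint may produce an error in just one row. The prover will therefore also send checksums of the arrays, and afterwards a random linear sketch of each array. If many of these sketches disagree with the arrays $z_i^*$, a random sample finds a disagreement. If only few disagree, the checksums force them to be the sketches of arrays that were fixed before the randomness was chosen. Such arrays can be tested through their sketches.

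\subsection*{Checksums and sketches}

Fix a level and a prime $p$ with $T<p<2T$. Put
\[
d=u^4=k/u^2\qquad\text{and}\qquad m=2d\log k .
\]

\begin{lem}\label{lem:H}
In time $T^{o(1)}$ one can compute a matrix $H\in\{0,1\}^{m\times k}$ in which any $2d$ columns are linearly independent over $\F_p$.
\end{lem}

\begin{proof}
Choose the columns greedily over $\F_2$, each time avoiding all sums of fewer than $2d$ earlier columns. There are at most $k^{2d-1}<2^m$ such sums, so this is possible. It takes time $2^{O(k\log k)}=T^{o(1)}$. Any $2d$ columns are now independent over $\F_2$, so they have a $2d\times 2d$ minor with odd determinant. This determinant has absolute value at most $k!<p$, and hence is nonzero modulo $p$.
\end{proof}

For a family $y=(y_i)_{i\in[k]}$ of arrays or vectors, $Hy$ denotes the family of the $m$ sums $\sum_iH_{r,i}\,y_i$.

Let $\lambda_s\in\F_p[X]$, for $s\in[h]$, be the Lagrange polynomials for the points $0,\dots,h-1$. For an array $y$ we write
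\[
y(X)=\sum_{s\in[h]}\lambda_s(X)\,y_s .
\]
This is a vector of polynomials of degree less than $h$, and $y(s)=y_s$ modulo $p$. We also put $V(X)=\prod_{s\in[h]}(X-s)$.

A \emph{challenge} consists of a number $\alpha\in\{h,\dots,h+T/2-1\}$ and four vectors $\rho_1,\dots,\rho_4\in\{0,1\}^\ell$. The \emph{fingerprints} of a field $w$ are the four inner products $\langle w,\rho_1\rangle,\dots,\langle w,\rho_4\rangle$ modulo $p$. The \emph{sketch} $\Lambda(y)$ of an array $y$ consists of the vector $y(\alpha)$ and the fingerprints of all fields of all the vectors $y_s$. For a fixed challenge, $\Lambda$ is linear over $\F_p$, and a sketch has $L+O(h)$ coordinates.

Computing $y(\alpha)$ directly would be too slow, but a claimed value can be tested with the method of Freivalds \cite{Fre79}. An array of nonnegative integers is \emph{given in $w$ bit planes} if it is presented as $\sum_{e\in[w]}2^ey^{(e)}$, with arrays of bits $y^{(e)}$.

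\begin{lem}\label{lem:test}
There is a probabilistic test that takes a challenge, an array $y$ given in $w$ bit planes, and a vector $v$, and runs in time $O(wT/k)$. It always accepts if $v=\Lambda(y)$, and otherwise accepts with probability at most $1/16$.
\end{lem}

\begin{proof}
The integer inner product of two bit strings can be computed in linear time, by scanning both and incrementing a counter. Working plane by plane, we can therefore compute all fingerprints of $y$ in time $O(w(hL+h\log^3T))=O(wT/k)$. We compare them with those in $v$.

Let $a$ be the value that $v$ claims for $y(\alpha)$. Choose $\tau\in\{0,1\}^L$ at random, compute the $h$ numbers $\langle y_s,\tau\rangle$ in the same way, and check that
\[
\langle a,\tau\rangle=\sum_{s\in[h]}\lambda_s(\alpha)\langle y_s,\tau\rangle\qquad\text{in }\F_p .
\]
The numbers $\lambda_s(\alpha)$ are obtained with $O(h)$ field operations, from the product formula for $\lambda_0(\alpha)$ and
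\[
\lambda_{s+1}(\alpha)=-\lambda_s(\alpha)\,\frac{(\alpha-s)(h-1-s)}{(\alpha-s-1)(s+1)} .
\]
So the time bound is unchanged. If $a\ne y(\alpha)$, the check succeeds with probability at most $1/2$. We perform it four times.
\end{proof}

\subsection*{The protocol}

\noindent\emph{First message.} The prover sends
\begin{enumerate}[--]
\item a level, a prime $p$ with $T<p<2T$, a skeleton, and a hint for this level;
\item arrays $\sigma=(\sigma_r)_{r\in[m]}$ with entries in $[2k]$, each given in $1+\log k$ bit planes;
\item a polynomial $g\in\F_p[X]$ of degree at most $\Delta h$.
\end{enumerate}

\noindent\emph{Second message.} The verifier sends a uniformly random challenge.

\smallskip\noindent\emph{Third message.} The prover sends vectors $v=(v_i)_{i\in[k]}$, where $v_i$ is claimed to be the sketch of row $i$. We write $a_i\in\F_p^L$ for the part of $v_i$ that is claimed to be the value at $\alpha$.

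\smallskip\noindent\emph{Decision.} The verifier rejects if a message does not have the prescribed form. Otherwise it accepts if the following four checks succeed.
\begin{enumerate}[(V1)]
\item $\sum_{i\in[k]}Q(a_i)=g(\alpha)V(\alpha)$ in $\F_p$.
\item In every equation of the skeleton, the two sides have the same fingerprints. The fingerprints of fields are taken from $v$, and those of known strings are computed.
\item For every $r\in[m]$, the test of Lemma~\ref{lem:test} accepts $(Hv)_r$ as the sketch of $\sigma_r$.
\item For $3u^2$ independent and uniformly random rows $i$, the test accepts $v_i$ as the sketch of $z_i^*$.
\end{enumerate}

\begin{lem}\label{lem:time}
The verifier runs in time $O(n+T/J)$.
\end{lem}

\begin{proof}
The verifier stops reading a message as soon as it is too long. The parameters can be computed in time $O(n+\sqrt T)$, the primality of $p$ is checked by trial division, and $H$ is computed by Lemma~\ref{lem:H}. The form of the hint is checked in one pass.

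The skeleton, the polynomial $g$ and the third message have $O(\Delta N\log T)$ bits together. For (V1) we evaluate $Q$ at $k$ points by Lemma~\ref{lem:Q}(c), and we evaluate $g$ and $V$ with $O(\Delta h)$ field operations.

For (V2), we attach the claimed fingerprints to the $5\kappa N$ visits and sort the visits by segment and then by slice. The two sides of every link become adjacent. The fingerprints of the initial contents are computed in time $O(n+B)$, apart from $O(\log T)$ steps per segment; all blank segments have the same ones. A header has only $O(\log B)$ bits before its padding, so its fingerprints take time $O(\log T)$.

Computing $Hv$ and fetching the sampled vectors $v_i$ take $k^{O(1)}$ passes over the third message. Since $N\le T/\log^{10}T$, all this work together takes time $O(n+T/J)$.

The arrays $\sigma_r$ have $m(1+\log k)=O(u^4\log^2u)$ bit planes in total. By Lemma~\ref{lem:test}, reading them and performing (V3) takes time
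\[
O\big(u^4\log^2u\cdot T/k\big)=O(T/u).
\]
By Lemmas~\ref{lem:gen} and~\ref{lem:test}, check (V4) takes time $O(n+T/J)+O(u^2T/k)$. The claim follows from $u\ge J$.
\end{proof}

\begin{lem}\label{lem:complete}
If $M$ accepts $x$, then a prover running in time $T^{O(1)}$ makes the verifier accept with probability $1$.
\end{lem}

\begin{proof}
The prover runs $M$ and sends a prime, the skeleton of the run, and the level and truthful hint from Lemma~\ref{lem:hint}. He sends $\sigma=Hz$, computed over the integers; its entries lie between $0$ and $k$.

All records $z_{i,s}$ are zeros of $Q$. So the polynomial $\sum_iQ(z_i(X))$ vanishes on $[h]$ and has degree at most $\Delta h$. The prover sends its quotient by $V$ as $g$. He answers the challenge with $v_i=\Lambda(z_i)$.

Now (V1) holds by the choice of $g$, (V2) by Lemma~\ref{lem:skeleton}, (V3) by linearity, and (V4) by Lemma~\ref{lem:gen}(a). All messages can be computed in time polynomial in $T$.
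\end{proof}

For soundness we need one more fact. A sum of squares can vanish in $\F_p$ although its terms do not, so $Q$ says little about arbitrary arrays over $\F_p$. The arrays that matter to us, however, come from rational numbers of small height.

\begin{lem}\label{lem:lift}
Let $z^*=(z_i^*)_{i\in[k]}$ be arrays of bits, and let $\sigma=(\sigma_r)_{r\in[m]}$ be arrays with entries in $[2k]$. Let $z'=(z'_i)_{i\in[k]}$ be arrays over $\F_p$ such that $Hz'=\sigma$ modulo $p$, and such that $z'_i\neq z_i^*$ for at most $d$ rows $i$. If
\[
\sum_{i\in[k]}Q(z'_{i,s})=0\ \text{ in }\F_p\qquad\text{for all }s\in[h],
\]
then every $z'_{i,s}$ is a correct record.
\end{lem}

\begin{proof}
Let $U$ be a set of exactly $d$ rows outside which $z'$ and $z^*$ agree. Let $E=\sigma-Hz^*$, computed over the integers. Its entries have absolute value at most $2k$, and $H(z'-z^*)=E$ modulo $p$.

The columns of $H$ indexed by $U$ are independent over $\F_p$. So there is a set $R\subseteq[m]$ of size $d$ such that the submatrix $A$ of $H$ on $R\times U$ is invertible modulo $p$. Put $D=|\det A|$; then $1\le D\le k!$. Define rational arrays $\hat z_i$ by
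\[
(\hat z_i)_{i\in U}=(z^*_i)_{i\in U}+A^{-1}(E_r)_{r\in R},\qquad\qquad \hat z_i=z_i^*\quad\text{for }i\notin U .
\]
By Cramer's rule, the entries of $D\hat z$ are integers, and the entries of $\hat z$ have absolute value at most $W=1+2k\cdot k!$. Since $A$ is invertible modulo $p$, the reduction of $\hat z$ modulo $p$ is $z'$.

Fix $s\in[h]$. The number $D^\Delta\sum_iQ(\hat z_{i,s})$ is a nonnegative integer, and by assumption it is divisible by $p$. By Lemma~\ref{lem:Q}(c), \eqref{eq:sizes} and $\Delta=O(\log\log T)$, it is at most
\[
(k!)^\Delta\cdot k\cdot B^{O(1)}(1+W)^\Delta\le2^{O((\log\log T)^3)}<p .
\]
Hence it is zero. By Lemma~\ref{lem:Q}(a), every $\hat z_{i,s}$ is a correct record. In particular it is a vector of bits, and so it equals $z'_{i,s}$.
\end{proof}

\begin{lem}\label{lem:sound}
If $M$ does not accept $x$, then the verifier accepts with probability at most $1/4$, whatever the prover does.
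\end{lem}

\begin{proof}
Fix a first message of the prescribed form. Its hint determines the arrays $z^*=(z_i^*)_{i\in[k]}$. For a challenge and an answer $v$, let
\[
S=\{\,i\in[k]: v_i\ne\Lambda(z_i^*)\,\}.
\]
We apply $\Lambda$ to families of arrays componentwise. Call $v$ \emph{dangerous} if it satisfies (V1) and (V2), and
\[
Hv=\Lambda(\sigma)\qquad\text{and}\qquad|S|\le d .
\]

An answer that is not dangerous is accepted with probability at most $1/8$. Indeed, it is rejected if it violates (V1) or (V2). If $Hv\ne\Lambda(\sigma)$, it passes (V3) with probability at most $1/16$. If $|S|>d=k/u^2$, then the sample in (V4) misses $S$ with probability at most $(1-u^{-2})^{3u^2}<1/16$, and a sampled row in $S$ passes its test with probability at most $1/16$.

It therefore suffices to show that a dangerous answer exists for at most a fraction $1/16+o(1)$ of the challenges. We work over $\F_p$. Let $E=\sigma-Hz^*$. For $s\in[h]$ and $c\in[L]$, let $E[s,c]\in\F_p^m$ consist of the entries of the $m$ arrays $E_r$ at position $(s,c)$. For $U\subseteq[k]$, let $C_U$ be the span of the columns of $H$ indexed by $U$. We distinguish two cases, which depend only on the first message.

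\medskip\noindent\emph{Case 1: There is no set $U$ with $|U|\le d$ such that all vectors $E[s,c]$ lie in $C_U$.}

We use a simple form of the proximity test for interleaved codes; compare \cite{RVW13,AHIV17}. For each $U$ with $|U|\le d$, choose a position $(s_U,c_U)$ with $E[s_U,c_U]\notin C_U$. Choose a linear form $\theta_U$ that vanishes on $C_U$ but not on this vector. Then
\[
P_U(X)=\sum_{s\in[h]}\lambda_s(X)\,\theta_U\big(E[s,c_U]\big)
\]
has degree less than $h$, and it is nonzero because $P_U(s_U)\ne0$.

If $v$ is dangerous, then $\Lambda(E)=H(v-\Lambda(z^*))$, and $v-\Lambda(z^*)$ vanishes outside $S$. Hence $\sum_s\lambda_s(\alpha)E[s,c]\in C_S$ for every $c$, and so $P_S(\alpha)=0$. There are at most $2^k\le\log T$ sets $U$. The probability that $\alpha$ is a root of some $P_U$ is therefore at most
\[
\frac{2^kh}{T/2}\le\frac{2\log T}{B}=o(1).
\]

\noindent\emph{Case 2: There is such a set $U$.}

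Then $E=Hy$ for a family $y$ of arrays that vanishes outside $U$. Put $z'=z^*+y$, so that $Hz'=\sigma$. The arrays $z'$ do not depend on the challenge.

If $v$ is dangerous, then $H(v-\Lambda(z'))=0$, and $v-\Lambda(z')$ vanishes outside $S\cup U$. Since $|S\cup U|\le2d$, Lemma~\ref{lem:H} gives
\begin{equation}\label{eq:bound}
v=\Lambda(z').
\end{equation}

Suppose first that $\sum_iQ(z'_{i,s})\ne0$ for some $s\in[h]$. Then the polynomial
\[
\sum_{i\in[k]}Q\big(z_i'(X)\big)-g(X)V(X)
\]
is nonzero at $s$ and has degree at most $(\Delta+1)h$. By \eqref{eq:bound} and (V1), a dangerous answer can exist only if $\alpha$ is one of its roots. This has probability at most $2(\Delta+1)/B=o(1)$.

Suppose finally that all these sums vanish. By Lemma~\ref{lem:lift}, the vectors $z'_{i,s}$ form a sequence of $N$ correct records. Since $M$ does not accept $x$, Lemma~\ref{lem:skeleton} shows that they violate an equation of the skeleton. The two sides of this equation are distinct bit strings that do not depend on the challenge. Their four fingerprints agree with probability at most $1/16$. By \eqref{eq:bound} and (V2), a dangerous answer can exist only in this event.

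\medskip
In all cases the verifier accepts with probability at most $1/8+1/16+o(1)\le1/4$.
\end{proof}

Lemmas~\ref{lem:time}, \ref{lem:complete} and~\ref{lem:sound}, together with $J=\Omega(\log^*T)$, prove our main result.

\begin{thm}\label{thm:main}
For every admissible time bound $T$,
\[
\DTIME(T)\subseteq\IP\big(n+T/\log^*T\big).
\]
The verifier's message has $(\log T)^{O(1)}$ bits, and the honest prover runs in time $T^{O(1)}$.
\end{thm}

The protocol has perfect completeness, so it remains correct when the coin tosses are replaced by universal choices. This gives back the third inclusion of Theorem~\ref{thm:known}.

The known deterministic time hierarchy for multitape machines is too coarse to turn a saving of $\log^*T$ into a separation. We use the nondeterministic hierarchy theorem \cite{SFM78,Zak83} instead. It states that $\NTIME(T_2)\not\subseteq\NTIME(T_1)$ whenever $T_2$ is time-constructible and $T_1(n+1)=o(T_2(n))$. The small explicit gap below is obtained in the same way as in Santhanam's refinement \cite{San01} of \cite{PPST83}.

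\begin{cor}\label{cor:sep}
For every integer $a\ge1$,
\[
\IP(n^a)\not\subseteq\DTIME\big(n^a(\log^*n)^{1/3}\big).
\]
In particular, $\DTIME(n^a)\subsetneq\IP(n^a)$.
\end{cor}

\begin{proof}
Let $T_1(n)=n^a\lceil(\log^*n)^{1/3}\rceil$, and suppose that $\IP(n^a)\subseteq\DTIME(T_1)$. Then also $\NTIME(n^a)\subseteq\DTIME(T_1)$. Put
\[
f(n)=n\big\lceil(\log^*n)^{1/(2a)}\big\rceil
\qquad\text{and}\qquad
T_2(n)=f(n)^a=\Theta\big(n^a(\log^*n)^{1/2}\big).
\]
Padding inputs of length $n$ to length $f(n)$ turns a language in $\NTIME(T_2)$ into a language in $\NTIME(n^a)$. The original language can therefore be decided deterministically in time $O(T_1(f(n)))=O(n^a(\log^*n)^{5/6})$. With Theorem~\ref{thm:main} we get
\[
\NTIME(T_2)\subseteq\DTIME(n^a\log^*n)\subseteq\IP(n^a)\subseteq\DTIME(T_1)\subseteq\NTIME(T_1).
\]
This contradicts the hierarchy theorem, since $T_1(n+1)=o(T_2(n))$.
\end{proof}

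\section{Final Remarks}\label{sec:final}

A single untrusted prover can save an unbounded factor in the running time of any deterministic multitape machine, down to the time needed to read the input (Theorem~\ref{thm:main}). This separates three-message proofs from determinism at every polynomial time bound $n^a$ (Corollary~\ref{cor:sep}).

The saving is small. The term $T/\log^*T$ comes from the length of the hint in Lemma~\ref{lem:hint}. The construction of the hint uses the fact that a head visits an interval of its tape, so the proof does not apply as it stands to random access machines.

We have not separated $\DTIME(n^a)$ from $\NTIME(n^a)$ for $a\ge2$. By Corollary~\ref{cor:sep}, at least one of the inclusions
\[
\DTIME(n^a)\subseteq\NTIME(n^a)\subseteq\IP(n^a)
\]
is strict. A natural next step would be a speed-up by Merlin--Arthur proofs, which have a single message. Our protocol needs all three messages, because the checksums must be fixed before the challenge and the sketches can only be computed after it.

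\end{document}
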